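\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\fA}{\mathfrak A}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\g}{\mathfrak g}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nb}{\overline N}
\newcommand{\cInd}{\operatorname{c-Ind}}
\newcommand{\sExt}{\mathcal{E}xt}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
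\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Coh}{Coh}

\begin{document}

\title[Compact inductions and coherent sheaves]{Compact inductions for $\GL_2(\Q_{p^f})$ and coherent sheaves on the Emerton--Gee stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F/\Q_p$ be unramified. We attach coherent sheaves on the Emerton--Gee stack to compact inductions of generic mod~$p$ representations of $\GL_2(\cO_F)$, and show that this functor preserves all $\Ext$ groups and their products, as predicted by the categorical $p$-adic Langlands conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Emerton, Gee and Hellmann \cite[\S6.1]{EGH} conjecture that the derived category of smooth $p$-power torsion representations of $\GL_d(F)$ embeds fully faithfully into that of coherent sheaves on the Emerton--Gee stack. Dotto, Emerton and Gee proved this for $\GL_2(\Q_p)$, $p\ge5$ \cite{DEG26}, using their localization theory \cite{DEG22}, which they do not expect to extend to other fields. In this paper we prove the conjecture on the generic generators of the mod~$p$ category for $\GL_2(F)$, where $F/\Q_p$ is unramified of any degree~$f$.

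\subsection{Initial statement of results}
Let $G=\GL_2(F)$, with centre $Z$, and let $K=\GL_2(\cO_F)$. Representations are smooth, over a large finite field $\F$ of characteristic $p$, and have a fixed central character. We write $[V]=\cInd_{KZ}^GV$. Let $\cX$ be the special fibre of the stack of rank two \'etale $(\varphi,\Gamma)$-modules with the corresponding determinant, and $\cX(\sigma)$ the irreducible component labelled by a Serre weight $\sigma$. A twist of $\bigotimes_j\Sym^{r_j}$ is \emph{$N$-generic} if $N\le r_j\le p-N$ for all $j$. Distances between weights are measured in the extension graph (Section~\ref{ss:weights}).

At a finite type point $x$ of a generic component, Taylor--Wiles patching gives a functor $[V]\mapsto M_x(V)$ to modules over a versal ring $R_x$ (Section~\ref{ss:recall}). We call a functor $[V]\mapsto\fA V$ to $\Coh(\cX)$ a \emph{descent} if it is exact in $V$, each $\fA\sigma$ is a line bundle on $\cX(\sigma)$, and its pullback to each $R_x$ is isomorphic to $M_x$.

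\begin{thm}\label{thm:A}
For all $f$ and $\ell$ there is an integer $N$ with the following property. Let $\sigma_0$ be $N$-generic. Consider the full subcategory of representations $[V]$ such that $V$ has length at most $\ell$ and its constituents are within distance $\ell$ of $\sigma_0$. On this category there is a fully faithful descent $\fA$, and it extends to isomorphisms
\[
\Ext^i_G([V],[V'])\xrightarrow{\ \sim\ }\Ext^i_\cX(\fA V,\fA V')\qquad(i\ge0)
\]
compatible with Yoneda products and with short exact sequences of $K$-representations.
\end{thm}

The conjectural functor is expected to restrict to a descent. We show that this property already forces full faithfulness on the generic part of the derived category.

\begin{thm}\label{thm:B}
For each $f$ there is an integer $N$ with the following property. Let $\mathfrak F$ be an exact $\F$-linear functor from the thick subcategory of $D(G)$ generated by all the $[V]$ to $D^b_{\mathrm{coh}}(\cX)$, which is a descent on those $V$ with generic constituents. Then $\mathfrak F$ is fully faithful on the thick subcategory generated by the $[\sigma]$ with $\sigma$ being $N$-generic.
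\end{thm}

This last subcategory contains the generic principal series and the universal supersingular modules $[\sigma]/T$.

\begin{rem}
We do not prove the whole conjecture for $\GL_2(F)$. Theorem~\ref{thm:A} is unconditional, but we do not extend $\fA$ to the triangulated envelope of its source, so the existence of $\mathfrak F$ is a hypothesis in Theorem~\ref{thm:B}. We also treat only generic weights and coefficients in $\F$, and we do not make $N$ explicit.
\end{rem}

\subsection{Applications}
In Section~\ref{sec:app} we deduce that the $\Ext$ groups between $[\sigma]$ and $[\sigma']$ vanish unless $\cX(\sigma)$ meets $\cX(\sigma')$. For generic weights this extends a vanishing result of \cite[\S4.3]{DEG22} to all~$f$. We also identify derived Iwahori--Hecke algebras of generic characters with $\Ext$ algebras of coherent sheaves, and show that patching is local on the category of Theorem~\ref{thm:A}.

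\subsection{The relationship with earlier work}
For $F=\Q_p$ our results are weaker than those of \cite{DEG26}, which builds on \cite{JNWE}. For $F\neq\Q_p$, the closest results that we know are the identification of $\End_G([\sigma])$ with the functions on $\cX(\sigma)$ in \cite{HJKLW,Lee}, and the comparison in \cite{Kan} of extensions of Serre weights with intersections of components. Derived mod~$p$ Hecke algebras are studied in \cite{OS,Ron}.

We rely on the multiplicity one theorems of \cite{BHHMS23,HW,Wang,BHHMS25}. The idea that patched lattices are determined at the generic points of the special fibre comes from \cite{EGS}; see \cite{Chan} for higher weights. The use of truncated projective envelopes for the Iwahori subgroup follows \cite{BHHMS23,DLH}. Letting $p$ tend to infinity along an ultrafilter is borrowed from \cite{BSS}.

\subsection{Methods of proof}
There is no analogue here of Colmez's construction, and we build $\fA$ by gluing patched modules. The module attached to a truncated projective envelope for the Iwahori subgroup is cyclic, and so descends to the structure sheaf of a union of potentially crystalline stacks. A growth estimate shows that every generic representation of $K$ is a subquotient of a sum of inductions of such envelopes, and this lets us descend all the others.

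Higher $\Ext$ classes between compact inductions can be effaced by enlarging \emph{both} arguments within the generic range. Thus $\fA$ acts on them, although it is only defined on an additive category. Many of the resulting classes on $\cX$ lie in higher coherent cohomology, and are invisible to patching. We compare the two sides on test objects. The Galois side becomes the cohomology of a line bundle on a toric stack, and its monomial basis matches the vertices of a half-line in the Bruhat--Tits tree.

\subsection{A brief guide to the paper}
Section~\ref{sec:prelim} is purely representation-theoretic. We construct $\fA$ in Section~\ref{sec:descent}, prove the two theorems in Section~\ref{sec:ff}, and give applications in Section~\ref{sec:app}.

\subsection{Notation and conventions}
Let $\F_q$ be the residue field of $F$. Let $\cO$ be a large finite extension of $\Z_p$, with uniformizer $\varpi$ and residue field $\F$; we enlarge it freely. The central character $\zeta:Z\to\cO^\times$ has order prime to~$p$.

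We write $I$ for the upper Iwahori subgroup, $I_1$ for its pro-$p$ radical, and $K_n$ for the congruence subgroups. The upper unipotent, lower unipotent and diagonal subgroups of level $p^n$ are $N_n$, $\Nb_n$ and $T_n$. Pro-$p$ subgroups are always taken modulo the centre. The maximal ideals of $\F[[K_1]]$ and $\F[[I_1]]$ are $\m_K$ and $\m_I$. The conjugates of the positive root, viewed as characters of $I$, are $\alpha_j$ for $j\in\Z/f$.

We abbreviate $\Ind_I^K$ to $\Ind$. Let $\Pi=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$ and $\chi^s=\chi^\Pi$. For a representation $E$ of $I$, the element $\Pi$ gives a natural isomorphism
\[
\theta_E:[\Ind E]\xrightarrow{\ \sim\ }[\Ind E^\Pi].
\]
For coherent sheaves on formal algebraic stacks we follow \cite[App.~B]{DEG26}.

\section{Preliminaries on smooth $\GL_2(F)$-representations}\label{sec:prelim}

\subsection{Large primes}\label{ss:ultra}
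Fix $f$, a sequence of data $(F,\cO,\zeta,\sigma_0)$ in which the genericity of $\sigma_0$ tends to infinity, and a non-principal ultrafilter on the index set. From now on every object is tacitly a sequence, assertions are required to hold for almost all indices, and $\Hom$, $\Ext$ and cohomology groups are replaced by their ultraproducts. A quantity is \emph{bounded} if it is almost always below some ordinary integer. Limits over $k$ are taken over ordinary integers.

A weight is \emph{nearby} if its distance from $\sigma_0$ is bounded. A character $\chi$ of $I$ is nearby if the constituents of $\Ind\chi$ are. Let $\cR_K$ and $\cR_I$ be the abelian categories of representations of $K$ and $I$ with bounded length and nearby constituents. By the \emph{size} of an object, or of a complex, we mean a bound for the lengths, distances and degrees involved.

Suppose that an assertion holds for all objects. Then for each $\ell$, and almost all indices, it holds for all objects of size at most $\ell$ at once, and the auxiliary objects that it provides have size bounded in terms of~$\ell$. (Otherwise, form a sequence of counterexamples.) It therefore suffices to prove our theorems in this setting. Also, a parameter which may take any ordinary value may be allowed to tend to infinity sufficiently slowly.

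\subsection{Serre weights and Iwahori characters}\label{ss:weights}
The \emph{family} of a character $\chi$ is the set of $\chi\alpha^\nu$ with $\nu\in\Z^f$ bounded. We use the following facts; see \cite[\S\S2--5]{BP}, \cite[\S\S2, 5.3]{BHHMS23} and \cite[\S2]{HW}.

\smallskip\noindent(W1) The extension graph identifies the nearby weights with $\Z^f$, which we give the sup norm. If $\Ext^1_K(\sigma,\sigma')\ne0$, then $\sigma-\sigma'=\pm e_j$ for some $j$.

\smallskip\noindent(W2) For nearby $\chi$, the representation $\Ind\chi$ is multiplicity free, and its constituents form a unit cube $c(\chi)$. Its cosocle is the vertex $\sigma$ with $\sigma^{I_1}=\chi$. Its subrepresentations correspond to the subsets closed under moving away from the cosocle. The representation $\Ind\chi^s$ has the same cube, with the opposite vertex as cosocle. Multiplying $\chi$ by $\alpha_j$ translates the cube and its cosocle by $\pm2e_j$, with a sign that is constant on the family. So the cubes of a family tile $\Z^f$, and there are $2^f$ nearby families.

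\smallskip\noindent(W3) For bounded $b\in\Z_{\ge0}^f$ put $W_b=\bigotimes_j\Sym^{2b_j}\otimes\det^{-b_j}$. Modulo $\varpi$, the product $W_b\otimes\sigma$ is the direct sum of the weights $\sigma+2\mu$ with $|\mu_j|\le b_j$. The projective envelope of $\sigma$ over $\GL_2(\F_q)$ contains $\sigma$ with multiplicity $2^f$, and its other constituents are at distance one.

\smallskip\noindent(W4) We have $\gr\F[[K_1]]=\Sym\g$, where $\g=\mathfrak{sl}_2^f$. The ring $\gr\F[[I_1]]$ is the enveloping algebra of a sum of $f$ Heisenberg algebras $\langle X_j,Y_j,H_j\rangle$, with $X_j,Y_j$ in degree one and $H_j=[X_j,Y_j]$. These elements lift to eigenvectors for the finite torus in $\F[[N_0]]$, $\F[[\Nb_1]]$, $\F[[T_1]]$, of weights $\alpha_j$, $\alpha_j^{-1}$, $1$.

\smallskip
Let $P_{\chi,k}$ be the projective envelope of $\chi$ modulo $\m_I^k$, and put $Q_{\chi,k}=\Ind P_{\chi,k}$. Right multiplication by $X_j$ and $Y_j$ gives maps $P_{\chi\alpha_j^{\pm1},k}\to P_{\chi,k}$, which we call \emph{arrows}. Counting monomials shows that, for all nearby $\chi$ and $\sigma$,
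\begin{equation}\label{eq:count}
[Q_{\chi,k}:\sigma]=\frac{(k/2)^{2f}}{(2f)!}+O(k^{2f-1}).
\end{equation}
An object of $\cR_I$ is the direct sum of its parts in the various families. Since $\gr\F[[I_1]]$ is a domain, its part in the family of $\chi$ is a subquotient of a sum of copies of some $P_{\chi,k}$. Objects of $\cR_K$ and $\cR_I$ are killed by bounded powers of $\m_K$ and $\m_I$. So $K_2$ acts trivially on the former, and $p$th powers in $I_1$ act trivially on the latter.

\subsection{Morphisms between compact inductions}
Let $\delta=\operatorname{diag}(1,p)$, and let $v_n=\delta^nv_0$ be the vertices of the standard apartment. The stabilizers of $v_0$ and of the oriented edge $(v_0,v_1)$ are $KZ$ and $IZ$.

\begin{lem}\label{lem:gen}
Let $C,C'$ be bounded complexes in $\cR_K$. Every chain map $[C]\to[C']$ is a sum of composites of $K$-equivariant chain maps and isomorphisms $\theta_E$, in which the intermediate complexes have bounded size.
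\end{lem}
\begin{proof}
We factor morphisms $[V]\to[V']$ functorially, which gives the case of complexes. A map $\cInd_U^GV\to\cInd_{U'}^GV'$ supported on $UgU'$ is given by its \emph{kernel}, a linear map $\phi$ such that $\phi(hv)=(g^{-1}hg)\phi(v)$ for $h\in U\cap gU'g^{-1}$. Kernels from $v_0$ to $(v_0,v_1)$ are $K$-maps. Kernels from $(v_0,v_1)$ to $v_1$ or to $(v_1,v_2)$ become $K$-maps after reversing the first edge by $\theta$. Along a geodesic, composition of morphisms is composition of kernels. So it suffices to factor a kernel $\phi$ from $v_0$ to $v_n$, $n\ge1$, through objects of $\cR_I$ placed on the intervening edges.

If $n=1$, we use the image of $\phi$. It is a quotient of $V|_I$, so it has boundedly many generators, with nearby characters. Each of $\Nb_1$, $T_1$, $N_0$ acts on it through the action of $K_1$ on $V$ or $V'$, hence with bounded nilpotence. It therefore lies in $\cR_I$.

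If $n\ge2$, then $\phi$ comes from a $T_0$-map $\bar\phi:V_{N_0}\to V'^{\Nb_0}$. Consider the smooth induction $\mathbf I=\Ind_{T_0N_0}^IV_{N_0}$. Let $e:\mathbf I\to V_{N_0}$ be evaluation at $1$, let $\iota$ be its section by $\Nb_1$-invariant functions, and let $a:V\to\mathbf I$ be the natural map. Let $E\subset\mathbf I$ be generated by the images of $a$ and $\iota$.

The dual of $a(V)$ is $\F[\Nb_1]\cdot(V^\vee)^{N_0}$, so it has bounded dimension. The translate of $\iota(c)$ by $\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$ takes the value $\operatorname{diag}((1+pyz)^{-1},1+pyz)c$ at $\left(\begin{smallmatrix}1&0\\pz&1\end{smallmatrix}\right)$. This is a polynomial of bounded degree in the conjugates of $yz$ modulo $p$. Hence $E\in\cR_I$.

Similarly, the $\delta^{-1}I\delta$-span $E'$ of $V'^{\Nb_0}$, viewed as a representation of $I$, lies in $\cR_I$. Kernels from one edge to the next are the $T_0$-maps from $N_0$-coinvariants to $\Nb_1$-invariants. Thus $\phi$ is the composite of the kernels $a$, $(\iota e)^{n-2}$, $\bar\phi e$, and the inclusion of $E'$ in~$V'$.
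\end{proof}

\subsection{Effacing $\Ext$ groups}
\begin{lem}\label{lem:koszul}
Let $H$ be a uniform pro-$p$ group, with $\gr\F[[H]]=\Sym\mathfrak h$. Let $Q$ be a finitely generated $\F[[H]]$-module whose $\m$-adic associated graded is a quotient of $\Sym\mathfrak h$ by linear forms. Then $H_i(H,\m^{a+1}Q)\to H_i(H,\m^aQ)$ is zero for all $i,a\ge0$.
\end{lem}
\begin{proof}
The truncation $(\gr Q)_{\ge a}$ has a linear resolution over $\Sym\mathfrak h$. By the spectral sequence of the filtration, $H_i(H,\m^aQ)$ is concentrated in filtration degree $a+i$. The map in question respects filtrations.
\end{proof}

\begin{prop}\label{prop:efface}
Let $U$ be $K$ or $I$, and let $V\in\cR_K$ and $V'\in\cR_U$. There are a surjection onto $V$ in $\cR_K$ and an injection of $V'$ in $\cR_U$ which together induce zero on $\Ext^i_G([V],\cInd_{UZ}^GV')$ for all $i>0$.
\end{prop}
\begin{proof}
By (W3) and (W4), the projective envelopes modulo $\m_K^k$ of nearby weights lie in $\cR_K$. They are summands of the representation induced from $\F[[K_1]]/\m_K^k$. The dual statement holds for truncated injective envelopes in $\cR_U$. By Mackey's formula, it therefore suffices to prove the following, for each $g\in G$. Put $\Gamma=K_1\times gU_1g^{-1}$, and let $H=K_1\cap gU_1g^{-1}$, embedded diagonally. Then the maps
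\[
H_i(H,\F[[\Gamma]]/\m_\Gamma^{k+1})\to H_i(H,\F[[\Gamma]]/\m_\Gamma^k)
\]
vanish for $i>0$.

We may take $g$ in the normalizer of the torus. Then $gU_1g^{-1}=N_aT_1\Nb_b$ for some $a,b\in\Z$, and $H=N_{\max(a,1)}T_1\Nb_{\max(b,1)}$ is uniform. Each of its three factors injects, modulo $p$th powers, into the Frattini quotient of one of the two factors of $\Gamma$. So $\mathfrak h$ is an abelian subalgebra, in degree one, of the graded Lie algebra of $\Gamma$. By (W4) and the Poincar\'e--Birkhoff--Witt theorem, $\F[[\Gamma]]$ is filtered free over $\F[[H]]$. Thus $\F[[\Gamma]]/\m_\Gamma^k$ is a sum of modules $\F[[H]]/\m^{k-d}$, compatibly in $k$. Now apply Lemma~\ref{lem:koszul} to $Q=\F[[H]]$.
\end{proof}

\begin{prop}\label{prop:psi}
Let $[V]\mapsto\fA V$ be a linear functor from compact inductions of objects of $\cR_K$ to $\Coh(\cX)$, exact in $V$. It extends to maps
\[
\psi:\Ext^i_G([V],[V'])\to\Ext^i_\cX(\fA V,\fA V')
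\]
compatible with products and with exact sequences in $\cR_K$. If $\fA$ is the restriction of an exact functor on derived categories, then that functor induces $\psi$.
\end{prop}
\begin{proof}
We allow $V$ and $V'$ to be bounded complexes. Let $C\to V$ and $V'\to C'$ run over quasi-isomorphisms of bounded complexes in $\cR_K$, up to homotopy. There is a spectral sequence
\[
E_1^{rs}=\textstyle\bigoplus_a\Ext^s_G([C^a],[C'^{a+r}])\Longrightarrow\Ext_G^{r+s}([V],[V']).
\]
Given surjections onto the terms of $C$, successive pullbacks produce a quasi-isomorphism to $C$ whose terms factor through them. The dual statement holds for $C'$. So by Proposition~\ref{prop:efface} the rows $s>0$ vanish in the colimit.

It follows that every class is represented by a chain map $[C]\to[C'][i]$, and that a chain map representing zero becomes null-homotopic after refining $C$ and $C'$. We define $\psi$ by applying $\fA$ to such a chain map. The last assertion of the proposition is then clear.

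It remains to show that $\psi(\eta\xi)=\psi(\eta)\psi(\xi)$. This is immediate if $\eta$ is a $K$-equivariant chain map or the inverse of a quasi-isomorphism. Suppose that $\eta=\theta_E$ for a complex $E$ in $\cR_I$. By the case $U=I$ of Proposition~\ref{prop:efface}, we can represent $\xi$ by a chain map into $[\Ind E']$, for a quasi-isomorphism $E\to E'$ in $\cR_I$. Its composite with $\theta_{E'}$ represents $\theta_E\xi$, and the identity follows. By Lemma~\ref{lem:gen}, a general $\eta$ is a sum of composites of morphisms of these kinds. They have bounded size, so by Section~\ref{ss:ultra} the identity holds for all of them at once.
\end{proof}

\subsection{A computation on the tree}
Fix a nearby weight $\sigma$. For any character $\chi$ of $I$, put
\[
A^i(\chi)=\varinjlim_k\Ext^i_G([Q_{\chi,k}],[\sigma])=\varinjlim_k\Ext^i_I(P_{\chi,k},[\sigma]).
\]
The $I$-orbits of vertices are represented by the $v_{-n}$ and the $\Pi v_{-n}$, for $n\ge0$. Accordingly $A=A_+\oplus A_-$, where $A_-(\chi)\cong A_+(\chi^s)$ via $\theta$. We write $A_n$ for the contribution of $v_{-n}$ to $A_+$.

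\begin{prop}\label{prop:tree}
There are $2^f$ characters $\chi_*$, lying in distinct families, with the following property. On a family containing none of them, $A_+$ vanishes. On the family of $\chi_*$ there is a degree $i$ such that $A^i_n(\chi)$ is a line for all $n$ and all $\chi\in\chi_*\alpha^{-\Z_{\ge0}^f}$, and all the other groups $A^{i'}_n(\chi)$ vanish. The arrows $X_j$ induce bijections between these lines. The colimits stabilize uniformly in $n$, so that $A_+$ is the ultraproduct of the sums $\bigoplus_nA_n$.
\end{prop}
\begin{proof}
The stabilizer of $v_{-n}$ in $I_1$ is $H=N_nT_1\Nb_1$. It acts on the corresponding copy of $\sigma$ through $H/H'\cong N_0/N_1$, where $H'=N_{n+1}T_1\Nb_1$ is uniform. Let $W'_k=\chi\otimes\F[[N_0]]/\m^k\subset P_{\chi,k}$, and consider the surjection
\[
\F[[H]]\otimes_{\F[[N_n]]}W'_k\to P_{\chi,k}.
\]
As an $H'$-module, the source is a sum of copies of $Q=\F[[H'/N_{n+1}]]$, indexed by the monomials $X^\nu$ with $|\nu|<k$. By (W4) the kernel is a corresponding direct sum, whose $\nu$th term lies between $\m^kQ$ and $\m^{\lfloor(k-|\nu|)/2\rfloor}Q$. By Lemma~\ref{lem:koszul}, the transition map from level $3k+2$ to level $k$ is zero on the $H'$-homology of this kernel. The Hochschild--Serre spectral sequence and Shapiro's lemma now give, uniformly in $n$,
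\[
A^i_n(\chi)=\varinjlim_k\Ext^i_{N_n}(W'_k,\sigma)^{T(\F_q)},
\]
compatibly with the arrows $X_j$.

As an $\F[[N_0]]$-module, $\sigma$ is $\F[[X_j]]/(X_j^{r_j+1})_j$. So $H^*(N_0,\sigma)$ is the sum of the characters $\chi_*=\sigma^{I_1}\prod_{j\in J}\alpha_j^{-r_j-1}$, in degree $|J|$, for $J\subset\Z/f$. By genericity these lie in distinct families. The module $W'_k$ has each $\chi\alpha^\nu$ with $\nu\ge0$ and $|\nu|<k$ once as a constituent, and at most one of these contributes. The proposition follows.
\end{proof}

\section{Descent of patched modules}\label{sec:descent}

\subsection{Recollections}\label{ss:recall}
We first state the geometric facts that we need.

\smallskip\noindent(X1) If $\sigma$ is nearby, then $\cX(\sigma)$ meets only the components at distance at most one. The stack $\cX$ is formally smooth along $\cX(\sigma)$, which has codimension $2f$ in it \cite{EG,CEGS}.

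\smallskip\noindent(X2) The reduced union of the $\cX(\sigma)$ over a bounded box is $[\prod_jC_j/\mathbf G_m^f]$. Here $C_j$ is a chain of copies of $\mathbf A^2\setminus0$, indexed by the $j$th coordinate of $\sigma$. Consecutive copies are glued transversally along a coordinate axis, on which their non-vanishing coordinates are mutually inverse. The component $\cX(\sigma)$ is the quotient of the corresponding product of copies. In a suitable basis $(\epsilon_j)$ of characters of $\mathbf G_m^f$, the two coordinates of its $j$th factor have weights $\epsilon_j\pm\epsilon_{j-1}$.

This is the case $n=2$ of \cite[Thm.~7.4.2]{LLHLM}, with the determinant fixed. The local model is a product of chains of projective lines, and $\mathbf A^2\setminus0=N\backslash\mathrm{SL}_2$ is the torus torsor over one line. Compare \cite{GKKSW}.

\smallskip\noindent(X3) A \emph{type} is a representation $\tau=W_b\otimes\Ind\chi$ over $\cO[1/p]$, with $b$ bounded and $\chi$ nearby. It is irreducible, with multiplicity free reduction. The corresponding potentially crystalline stack $\cX^\tau$ is an $\cO$-flat $p$-adic formal algebraic stack \cite{EG}. Its special fibre is generically reduced, and its components are the $\cX(\sigma)$ for the constituents $\sigma$ of $\tau$ (\cite{FLH} together with \cite{CEGS}; see also \cite{Chan}). Frobenius eigenvalues on Weil--Deligne representations give a map $\End_G([\tau])\to\cO(\cX^\tau)[1/p]$ \cite{EG,Lee}.

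\smallskip
By a \emph{point} we mean a finite type point $x$ of a nearby component. After globalizing $x$ as in \cite[App.~A]{GK}, patching at minimal level \cite{CEGGPS,DL} gives a power series ring $R_x$ over the framed deformation ring of $x$, and a module $M_\infty$ with an action of $G$. The functor $M_x(V)=M_\infty\otimes_{\cO[[K]]}V$ is exact on finite $\cO$-modules $V$, and is functorial for $G$-maps $[V]\to[V']$. Its fibre at the closed point is dual to $\Hom_K(V,\pi_x)$, for an admissible representation $\pi_x$. We write $\p_\sigma\subset R_x$ for the ideal of $\cX(\sigma)$, and $\mathcal F_x$ for the pullback of a sheaf to $R_x$. These pullbacks are exact and jointly faithful. With the usual normalizations, the following hold.

\smallskip\noindent(P1) $M_x(\sigma)\cong R_x/\p_\sigma$ \cite{EGS}. In particular, if $x\in\cX(\sigma)$ and $V$ has finite length, then $M_x(V)_{\p_\sigma}$ has length $[V:\sigma]$.

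\smallskip\noindent(P2) For a lattice in a type $\tau$, the patched module is supported scheme-theoretically on $\cX^\tau$. After inverting $p$, the algebra $\End_G([\tau])$ acts on it through the map in (X3) \cite[\S4]{CEGGPS}.

\smallskip\noindent(P3) For bounded $k$, the representation $\pi_x[\m_I^k]$ of $I$ is multiplicity free. This comes from the description of $\gr\pi_x^\vee$ in \cite[\S2]{BHHMS25}, which rests on \cite{BHHMS23,HW,Wang}.

\subsection{Patching truncated projective envelopes}
Let $\bar R=R_x/\varpi$, and let $J$ be the ideal of $\cX_{\mathrm{red}}$ in $\bar R$. By (X1) and (X2), in suitable coordinates
\[
J=(y_1z_1,\dots,y_sz_s,w_1,\dots,w_{2f-s}).
\]
Let $\mathcal Z_\chi$ be the reduced union of the $\cX(\sigma)$ for $\sigma\in c(\chi)$.

\begin{lem}\label{lem:cyclic}
Let $\chi$ be nearby. Then $M_x(Q_{\chi,k})\cong\bar R/I_k$ for an ideal $I_k\supset J^k$, and $I_1$ is the ideal of $\mathcal Z_\chi$. For each $a$ we have $I_k\subset J^a$ once $k$ is large, uniformly in~$x$.
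\end{lem}
\begin{proof}
Cyclicity follows from (P3) and Nakayama's lemma. The module $\bar R/I_1$ is a successive extension of distinct $R_x/\p_\sigma$, so it is reduced. Filtering $P_{\chi,k}$ by powers of $\m_I$ then gives $J^k\subset I_k$.

Let $\p=\p_\sigma$ with $x\in\cX(\sigma)$, so that $\bar R_\p$ is regular of dimension $2f$. If $I_k\not\subset\p^a$, then $(\bar R/I_k)_\p$ has length $O(ak^{2f-1})$. For large $k$ this contradicts \eqref{eq:count}. Finally, $\bigcap_\sigma\p_\sigma^a=J^a$, as one checks on monomials.
\end{proof}

\subsection{One family suffices}
\begin{prop}\label{prop:capture}
Fix a nearby $\chi$, and write $Q_k=Q_{\chi,k}$. Every object of $\cR_K$ is a subquotient of a finite sum of copies of some $Q_k$.
\end{prop}
\begin{proof}
Let $P$ be the projective envelope over $\F[[K]]$ of a nearby weight $\sigma$. Choose compatible maps $\phi_k:P\to Q_k$, with $\phi_{k_1}\ne0$ for some $k_1$, and let $L_k=\ker\phi_k$. It suffices to show that, for each $k_0$, some $L_k$ lies in $\m_K^{k_0}P$. Suppose not. We estimate
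\[
\mu(n,k)=[P/(L_k+\m_K^nP):\sigma]
\]
in two ways.

We have $\gr P=\Sym\g\otimes\bar P$, where $\bar P$ is the projective envelope over $\GL_2(\F_q)$. Let $\mathcal B$ be a polynomial ring with $f$ generators of degree one and $f$ of degree two. Let $h(n)$ be the dimension of its part of degree less than $n$, so that
\[
h(n)=\frac{n^{2f}}{2^f(2f)!}+O(n^{2f-1}).
\]
By (W3), the multiplicity $[\Sym^d\g\otimes\sigma:\sigma]$ is the dimension of the zero weight space of $\Sym^d\g$, which is $\dim\mathcal B_d$. Hence $[P/\m_K^nP:\sigma]=2^fh(n)$.

In bounded degrees, equivariant $\Sym\g$-linear maps $\Sym\g\otimes\sigma'\to\Sym\g\otimes\sigma$ are equivariant for $\mathrm{SL}_2^f$, again by (W3). Such a map is determined by its restriction to the Cartan subalgebra. There it is diagonal, with polynomial entries $\varphi_i(\xi)$ indexed by the weights $i$ common to $\sigma$ and $\sigma'$. For $\sigma'=\sigma$, the tautological maps and the Casimir elements have entries $i_j\xi_j$ and $\xi_j^2$. They satisfy no relation of bounded degree. By the dimension count above, the endomorphism algebra is therefore $\mathcal B$ in bounded degrees. (It is one of Kirillov's family algebras \cite{Kir}.)

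By assumption $\gr^dL_k\ne0$ for some $d<k_0$. By (W3) and adjunction, the socle of $\Sym^d\g\otimes\bar P$ is $\Sym^d\g\otimes\sigma$. So $\gr L_k$ contains the image of a non-zero map $\varphi$ of degree $d$ as above. Let $\varphi^*$ be its transpose. Up to non-zero constants, the entries of $\varphi\varphi^*$ are $\varphi_i(\xi)\varphi_i(-\xi)$, so this is a non-zero element of $\mathcal B_{2d}$. Its multiples contribute at least $h(n-2k_0)$ copies of $\sigma$ to $\gr^{<n}L_k$. Therefore, uniformly in $k$,
\begin{equation}\label{eq:upper}
\mu(n,k)\le(1-2^{-f})\frac{n^{2f}}{(2f)!}+O(n^{2f-1}).
\end{equation}

Now write $\sigma\in c(\chi\alpha^\nu)$, and take $k=2n-|\nu|$, where $|\nu|=\sum_j|\nu_j|$. The space $\m_K^nP_{\chi,k}$ is spanned by words with at least $n$ letters among the $Y_j$ and $H_j$. In such a word of weight $\alpha^\nu$, there are at most $|\nu|$ more letters $Y_j$ than letters $X_j$. So the word lies in $\m_I^{2n-|\nu|}$, and acts by zero. Thus $\sigma$ does not occur in $\m_K^nQ_k$, and $\mu(n,k)=[\phi_k(P):\sigma]$.

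Choose $x\in\cX(\sigma)$ and let $\p=\p_\sigma$. By Lemma~\ref{lem:cyclic}, $M_x(\phi_k(P))_\p$ is an ideal of $(\bar R/I_k)_\p$. It has non-zero image in $(\bar R/I_{k_1})_\p$, so it contains an element of order less than $k_1$. Its colength is therefore $O(k^{2f-1})$. By \eqref{eq:count} we obtain $\mu(n,k)=n^{2f}/(2f)!+O(n^{2f-1})$, contradicting \eqref{eq:upper}.
\end{proof}

\subsection{Gluing}
Suppose that $\fA$ is an exact functor on $\cR_K$, together with isomorphisms of functors $\fA(-)_x\cong M_x$. We call a $G$-map $u$ \emph{algebraic} for $\fA$ if the $M_x(u)$ are the pullbacks of a single map of sheaves, which is then unique.

\begin{prop}\label{prop:glue}
For each nearby family there is such a functor $\fA$, for which $\theta_E$ is algebraic whenever $E\in\cR_I$ has its constituents in the family.
\end{prop}
\begin{proof}
\emph{Step 1: lifting to characteristic zero.} Fix $\chi$ in the family, and an integer $n$. Consider the representations $W_b\otimes\chi'$ of $I$, with all $b_j\le n$, whose reductions contain $\chi$. Let $S_I$ be the image of $\cO[[I]]$ in the product of their endomorphism rings, and let $\tilde P$ be the projective envelope of $\chi$ over $S_I$. Then $P=\Ind\tilde P$ is a lattice in a sum of distinct types $\tau$. Let $S$ be the image of $\cO[[K]]$ in $\End(P)$.

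If $k\le n$, then $\tilde P$ surjects onto $P_{\chi,k}$. Dually, we must show that a function on $I_1$ killed by $\m_I^k$ is the reduction of an $\cO$-valued sum of matrix coefficients of the $W_b$. (Characters of $I/I_1$ then separate the cosets.) Expand the function in Mahler coordinates for the Iwahori decomposition. It is a polynomial of degree less than $k$ in the reductions of the conjugates of $ab$, $ac/p$ and $(a^2-1)/p$, where $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2$. These are matrix coefficients of the adjoint and trivial representations, as required.

Let $n$ tend to infinity slowly. Then every $E$ as in the statement is an $S_I$-module. By Proposition~\ref{prop:capture}, every object of $\cR_K$ is an $S$-module.

The module $M_x(P)$ is $\cO$-flat, and it is cyclic by (P3). Each irreducible component of $\cX^\tau$ at $x$ passes through some $\p_\sigma$. By generic reducedness it is the only component that does, so by (P1) it lies in the support. Thus $M_x(P)$ is free of rank one over the pullback of $\cO_{\mathcal Y}$, where $\mathcal Y=\bigcup_\tau\cX^\tau$. We choose a generator for each $x$.

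\emph{Step 2: lattices.} Let $V$ be a finite $\cO$-flat $S$-module, and put $\mathbf H=\Hom_K(P,V)$. The generators identify $M_x(V)[1/p]$ with the pullback of
\[
\cV=\textstyle\bigoplus_\tau\Hom_K(\tau,V[1/p])\otimes\cO_{\cX^\tau}[1/p].
\]
Let $\cV_m\subset\cV$ be the $\cO_{\mathcal Y}$-span of $p^{-m}\mathbf H$. For $m$ large, independently of $x$, we have $(\cV_0)_x\subset M_x(V)\subset(\cV_m)_x$. For a weight $\sigma$, let $\cV_\sigma\subset\cV_m$ be spanned by those $\phi\in p^{-m}\mathbf H$ for which $\sigma$ does not occur in $(\phi(P)+V)/V$.

We claim that, for $m$ large, $(\cV_\sigma)_x$ and $M_x(V)$ have the same localization at $\p=\p_\sigma$. The first is contained in the second by (P1). For the converse, let $P_\sigma$ be the projective envelope of $\sigma$ over $S$. The localization $M_x(V)_\p$ is generated by the images of $M_x(P_\sigma)_\p$ under the maps $P_\sigma\to V$. Apply this first to $V=P$. Since $M_x(P)_\p$ is cyclic, a single map $a:P_\sigma\to P$ is surjective at $\p$. This says that $\sigma$ does not occur in its cokernel, a condition which does not involve~$x$.

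Now $P_\sigma[1/p]$ is the sum of the types containing $\sigma$, each occurring once, so $a$ is injective. Any map $P_\sigma\to V$ can thus be written as $\phi a$ with $\phi\in\mathbf H[1/p]$. For $m$ large this $\phi$ lies in $\cV_\sigma$, which proves the claim.

Let $\mathcal G_\sigma$ be the quotient of $\cV_m/\cV_\sigma$ by its largest subsheaf whose support does not contain $\cX(\sigma)$. Define
\[
\fA V=\ker\bigl(\cV_m\to\textstyle\bigoplus_\sigma\mathcal G_\sigma\bigr).
\]
Since $\cX(\sigma)$ is smooth, $(\mathcal G_\sigma)_x$ is the image of $(\cV_m/\cV_\sigma)_x$ in its localization at $\p_\sigma$. By (P1), the associated primes of $M_x(V)[1/p]/M_x(V)$ are among the $\p_\sigma$. Hence $(\fA V)_x=M_x(V)$. It follows that $\fA V\subset\cV$ is independent of $m$ and functorial in $V$. For an arbitrary finite $S$-module we put $\fA V=\fA S\otimes_SV$. This functor pulls back to $M_x$, and so is exact.

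\emph{Step 3: the maps $\theta$.} By naturality and a presentation of $E$, it suffices to treat $E=S_I$. The representations $\Ind S_I$ and $\Ind S_I^\Pi$ are both $S$-modules, since they become isomorphic after inverting $p$. Under such an isomorphism, $\theta_{S_I}$ is a matrix with entries in the algebras $\End_G([\tau])$. By (P2) and (X3), the maps $M_x(\theta_{S_I})[1/p]$ come from a map of the sheaves $\cV$. That map preserves the lattices of Step~2, because it does so at every~$x$.
\end{proof}

\begin{thm}\label{thm:descent}
There is a descent on the category of all $[V]$ with $V\in\cR_K$.
\end{thm}
\begin{proof}
Let $\fA$ be the functor of Proposition~\ref{prop:glue} for the family of $\chi$. By Lemma~\ref{lem:gen}, it suffices to show that every $\theta_E$ is algebraic for $\fA$. We may assume that $E$ belongs to a single family. Let $\fA'$ be the functor attached to that family.

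Let $\mathcal C$ be the category of subquotients of finite sums of copies of $Q_{\chi,k}$. By Proposition~\ref{prop:capture}, we can take $k$ so large that $\mathcal C$ contains $\Ind E$ and $\Ind E^\Pi$. This is the module category of a finite $\F$-algebra. So the natural transformations $\fA'|_{\mathcal C}\to\fA|_{\mathcal C}$ form a coherent sheaf $\mathcal N$, with $\mathcal N_x=\End(M_x|_{\mathcal C})$.

An endomorphism of $M_x|_{\mathcal C}$ acts on the cyclic module $M_x(Q_{\chi,k})$ by a scalar. By exactness it acts by the same scalar on all of $\mathcal C$. Therefore $\mathcal N$ is a line bundle on the support of $\fA Q_{\chi,k}$, and $\mathcal N\otimes\fA'\cong\fA$ on $\mathcal C$. Tensoring $\fA'(\theta_E)$ with $\mathcal N$ gives the required map.
\end{proof}

\section{Full faithfulness}\label{sec:ff}
Let $\fA$ be any descent, and let $\psi$ be as in Proposition~\ref{prop:psi}. Fix a nearby weight $\sigma$ and a nearby family. We compare $A^i(\chi)$ with
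\[
B^i(\chi)=\varinjlim_k\Ext^i_\cX(\fA Q_{\chi,k},\fA\sigma).
\]

\subsection{Line bundles on $\cX(\sigma)$}
Let $\chi_0$ be the member of the family whose cube contains $\sigma$. Let $d_j=\pm e_j$ point from $\sigma$ out of this cube. Index the family so that $c(\chi_\nu)=c(\chi_0)+2\sum_j\nu_jd_j$. Let $\mathsf S$ be the set of directions in which $\sigma$ differs from the cosocle of $\Ind\chi_0$, and put $\mathsf S(\nu)=\{j:\nu_j>0\}$.

By (X2), $\cX(\sigma)$ has coordinates $y_j,z_j$ cutting out the divisors
\[
D_j^-=\cX(\sigma)\cap\cX(\sigma-d_j),\qquad D_j^+=\cX(\sigma)\cap\cX(\sigma+d_j).
\]
By Lemma~\ref{lem:cyclic}, the restriction $L_\nu$ of $\fA Q_{\chi_\nu,k}$ to $\cX(\sigma)$ is a line bundle, independent of large $k$. Put $\cL_\nu=L_\nu^{-1}\otimes\fA\sigma$.

\begin{lem}\label{lem:B}
We have $B^i(\chi_\nu)=H^i(\cX(\sigma),\cL_\nu)$.
\end{lem}
\begin{proof}
At each point, $J$ is generated by a regular sequence $(g_i)$ which kills $\fA\sigma$. By Lemma~\ref{lem:cyclic}, the ideals $I_k$ are uniformly cofinal with the ideals $(g_i^a)$. By the Koszul complex, the map
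\[
\Ext^s_{\bar R}(\bar R/(g_i^a),M_x(\sigma))\to\Ext^s_{\bar R}(\bar R/(g_i^{a+1}),M_x(\sigma))
\]
is zero for $s>0$. Now take the colimit of the local-to-global spectral sequences.
\end{proof}

\begin{lem}\label{lem:bundles}
There are isomorphisms
\[
\cL_\nu\cong\cO\Bigl(-\sum_{j\in\mathsf S}D_j^--\sum_{j\in\mathsf S(\nu)}D_j^+\Bigr),
\]
under which the arrows pointing towards $\nu=0$ are the natural inclusions. Moreover, the monomial $t=\prod_{j\notin\mathsf S}y_j\prod_{j\in\mathsf S}y_j^{-1}$ is $\mathbf G_m^f$-invariant.
\end{lem}
\begin{proof}
The sheaf $\fA\Ind\chi_0$ is a line bundle on $\mathcal Z_{\chi_0}$. Let $V_0\subset\Ind\chi_0$ be the subrepresentation with cosocle $\sigma$. By (W2), its constituents are the vertices that agree with $\sigma$ in the directions of $\mathsf S$. So $\fA V_0$ consists of the sections vanishing on the other components, and $\fA\sigma$ is its restriction to $\cX(\sigma)$. By (X2) this gives the formula for $\cL_0$.

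For $\chi_0^s$ the same argument replaces $\mathsf S$ by its complement. Since $\fA\Ind\chi_0\cong\fA\Ind\chi_0^s$ via $\theta$, the divisor of $t$ is principal on the stack. The only units on $(\mathbf A^2\setminus0)^f$ are constants, so $t$ is invariant.

Now let $x\in\cX(\sigma)$. Up to a fixed line, the fibre of $\cL_\nu$ at $x$ is the $\chi_\nu$-eigenspace of $\bigcup_k\pi_x[\m_I^k]$. Each of these eigenspaces is a line, and the arrows act as $X_j$ and $Y_j$. The $\nu$th line is in the socle exactly when $x\in\mathcal Z_{\chi_\nu}$. This happens exactly when $\nu$ lies in the box $\{0,1\}^{\Sigma}\times\{0\}^{\Sigma^c}$, where $\Sigma=\{j:x\in D_j^+\}$.

The operators $X_jY_j$ and $Y_jX_j$ are nilpotent and preserve these lines, so they vanish. By (W4), letters with different indices commute modulo longer words of the same weight. A word that is not of minimal length for its weight contains some $X_j$ and $Y_j$. Descending induction on length now shows that all such words vanish, and hence that letters with different indices commute.

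Every non-zero vector can be carried to a non-zero vector of the socle by some word. That word is monotone in each coordinate, and can be reordered at will. It follows that a step is non-zero if it moves a coordinate towards the box, and is zero otherwise. Hence the map $\cL_\nu\to\cL_0$ along a shortest path is independent of the path, and vanishes exactly on $\bigcup_{j\in\mathsf S(\nu)}D_j^+$.

To find the order of vanishing along $D_j^+$ we may take $\nu=e_j$. The cokernel of the sum of all the arrows into $L_{e_j}$ is the restriction of $\fA\Ind\chi_{e_j}$, which is a line bundle on the reduced divisor $D_j^+$. All these arrows except the one from $L_0$ vanish identically, by what we have just shown. So the order is one.
\end{proof}

\begin{lem}\label{lem:toric}
The cohomology of $\cL_\nu$ is concentrated in degree $|\mathsf S(\nu)|$. It is $\F[t]$ if $\mathsf S(\nu)=\mathsf S$, it is $t^{-1}\F[t^{-1}]$ if $\mathsf S(\nu)=\mathsf S^c$, and it is zero otherwise.
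\end{lem}
\begin{proof}
By the K\"unneth formula, a basis is given by the invariant monomials $\prod_jy_j^{a_j}z_j^{b_j}$ such that, for each $j$, one of the following holds:
\[
\text{(0) }\ a_j\ge1_{\mathsf S}(j),\ b_j\ge1_{\mathsf S(\nu)}(j);\qquad\text{(1) }\ a_j<1_{\mathsf S}(j),\ b_j<1_{\mathsf S(\nu)}(j).
\]
The degree is the number of indices of kind (1). Let $a'_j,b'_j$ be obtained from $a_j,b_j$ by changing signs when $j\in\mathsf S$. By (X2) and the invariance of $t$, the monomial is invariant if and only if
\[
a'_{j-1}+b'_{j-1}=a'_j-b'_j\qquad\text{for all }j.
\]
In particular $\sum_jb'_j=0$.

In both cases (0) and (1) we have $a_jb_j\ge0$. So $|a_j+b_j|\ge|a_j-b_j|=|a_{j-1}+b_{j-1}|$. Going round the cycle forces equality, that is, $a_jb_j=0$. If $b_j\ne0$ then $a_j=0$, so $j$ is of kind (0) if $j\notin\mathsf S$ and of kind (1) if $j\in\mathsf S$. Either way $b'_j>0$. Hence all the $b_j$ vanish, and the monomial is a power $t^n$.

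The indices of kind (1) are then those in $\mathsf S(\nu)$. The conditions on the $a_j$ say that this set is $\mathsf S$ if $n\ge0$, and $\mathsf S^c$ if $n<0$.
\end{proof}

\subsection{Hecke operators and monomials}
Put $s=|\mathsf S|$ and $\chi_1=\chi_{1_{\mathsf S}}$. The cosocle of $\Ind\chi_1$ is $\sigma_1=\sigma+\sum_{j\in\mathsf S}d_j$. Let $U$ be the endomorphism of $[\Ind\chi_1]$ obtained by composing $\Ind\chi_1\twoheadrightarrow\sigma_1\hookrightarrow\Ind\chi_1^s$ with $\theta^{-1}$.

\begin{prop}\label{prop:class}
There is a class $\gamma\in\Ext^s_K(\Ind\chi_1,\sigma)$ such that, for all $n\ge0$, the image of $\psi(\gamma U^n)$ in $B^s(\chi_1)=\F[t]$ is a non-zero multiple of $t^n$.
\end{prop}
\begin{proof}
Take a point $x\in\cX(\sigma)$ lying on no other component. For $0\le\nu\le1_{\mathsf S}$, let $E_\nu\subset\pi_x$ be the representation of $I$ generated by the $\chi_\nu$-line. By the proof of Lemma~\ref{lem:bundles}, its constituents are the $\chi_\mu$ with $0\le\mu\le\nu$. The inclusions give an exact Koszul complex
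\[
0\to E_0\to\textstyle\bigoplus_{|\nu|=1}E_\nu\to\dots\to E_{1_{\mathsf S}}\to\chi_1\to0.
\]
Call a weight \emph{remote} if it agrees with the cosocle of $\Ind\chi_0$ in some direction of $\mathsf S$.

The non-remote constituents of $\Ind E_\nu$ form a subrepresentation $V_\nu$. Otherwise there would be a non-split subquotient of length two, with remote socle and non-remote cosocle. By (W1) its two constituents would lie in a common cube $c(\chi_\mu)$. By (W2) they are linked in the opposite order in $\Ind\chi_\mu$, and this is impossible in a multiplicity free representation.

The $V_\nu$ form a resolution of $\Ind\chi_1$, and $V_0$ surjects onto $\sigma$. Let $\gamma$ be the resulting class.

Put $D=\bigcap_{j\in\mathsf S}D_j^+=\mathcal Z_{\chi_1}\cap\cX(\sigma)$, which has codimension $s$ in $\cX(\sigma)$. The derived restriction of $\fA\Ind\chi_1$ to $\cX(\sigma)$ is supported on $D$. So the sheaves $\sExt^i(\fA\Ind\chi_1,\fA\sigma)$ vanish for $i<s$, and
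\[
\Ext^s_\cX(\fA\Ind\chi_1,\fA\sigma)=\Ext^s_{\cX(\sigma)}(L_{1_{\mathsf S}}|_D,\fA\sigma)=H^0(D,\cL_0|_D)=H^0(D,\cO_D).
\]
In particular, $\psi(\gamma)$ can be computed in a neighbourhood of $D$.

Remote components do not meet $D$, so near $D$ we have $\fA V_\nu=\fA\Ind E_\nu$. The restriction of this sheaf to $\cX(\sigma)$ is $L_\nu$. By Lemma~\ref{lem:bundles}, our resolution restricts to the Koszul resolution of $L_{1_{\mathsf S}}|_D$. The map $\fA V_0\to\fA\sigma$ restricts to the rational section $1$ of $\cL_0$. Hence $\psi(\gamma)$ is a non-zero constant.

The endomorphism $\fA U$ is a function on $\mathcal Z_{\chi_1}$. By construction, its divisor on $\cX(\sigma_1)$ is the sum of the $f$ intersections with the adjacent components of $\mathcal Z_{\chi_1}$. It is thus a constant times the product of the corresponding coordinates. By (X2), the $j$th of these restricts on $D$ to $y_j$ if $j\notin\mathsf S$, and to $y_j^{-1}$ if $j\in\mathsf S$. So $\psi(\gamma U^n)$ is a non-zero multiple of $t^n|_D$.

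Finally, the map $H^0(D,\cL_0|_D)\to H^s(\cL_{1_{\mathsf S}})$ is the connecting map of the Koszul resolution. In \v{C}ech cohomology it sends the monomial $t^n$ to $\pm t^n$.
\end{proof}

\begin{prop}\label{prop:test}
The map $\psi:A^i(\chi)\to B^i(\chi)$ is bijective for all $i$ and all nearby~$\chi$.
\end{prop}
\begin{proof}
The image of $\gamma$ in $A^s(\chi_1)$ lies in $A_0^s(\chi_1)$, and is non-zero by Proposition~\ref{prop:class}. It is killed by every arrow, because it comes from $\Ext^s_I(\chi_1,\sigma)$. So $\chi_1$ is the character $\chi_*$ of Proposition~\ref{prop:tree}.

Every line $A_0^s(\chi)$ is carried bijectively to $A_0^s(\chi_1)$ by arrows. Hence $\psi$ is injective on it, and $B^s$ is non-zero on the whole orthant $\chi_1\alpha^{-\Z_{\ge0}^f}$. By Lemma~\ref{lem:toric}, $B^s$ vanishes at those neighbours of $1_{\mathsf S}$ for which $\mathsf S(\nu)\ne\mathsf S$. So this orthant, which is the support of $A_+$, is $\{\mathsf S(\nu)=\mathsf S\}$.

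Applying this to the family of $\chi_0^s$ shows that the support of $A_-$ is $\{\mathsf S(\nu)=\mathsf S^c\}$. By Lemma~\ref{lem:toric}, the two sides therefore vanish outside these two disjoint orthants, and are concentrated in the same degree on each. By the symmetry given by $\theta$, it suffices to treat the first orthant. There the arrows towards $\chi_1$ are bijective on both sides, by Proposition~\ref{prop:tree} and Lemma~\ref{lem:bundles}. So we may take $\chi=\chi_1$.

The operator $U$ moves supports in the tree by at most one step. Hence the images of $\gamma,\gamma U,\dots,\gamma U^n$ lie in $\bigoplus_{m\le n}A_m^s(\chi_1)$, which has dimension $n+1$. By Proposition~\ref{prop:class}, $\psi$ sends them to non-zero multiples of $1,t,\dots,t^n$. They therefore form a basis, and $\psi$ is bijective.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{lem}\label{lem:devissage}
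Let $\psi:A^*\to B^*$ be a morphism of contravariant $\delta$-functors on $\cR_K$. Suppose that it is bijective on $\varinjlim_k$ of the values at $Q_{\chi,k}$, for every nearby $\chi$. Then it is bijective.
\end{lem}
\begin{proof}
We prove by induction on $n\ge-1$ that, for all objects, $\psi^i$ is bijective for $i<n$ and injective for $i=n$. By the five lemma this property is stable under extensions, so it suffices to prove the inductive step for a weight $\sigma'$. Take $\chi=\sigma'^{I_1}$, and let $V_k$ be the kernel of $Q_{\chi,k}\twoheadrightarrow\sigma'$. Apply the five lemma to the colimit of the resulting long exact sequences, using the inductive hypothesis for the $V_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Theorem~\ref{thm:descent} gives $\fA$, and Proposition~\ref{prop:psi} gives $\psi$. By Proposition~\ref{prop:test} and Lemma~\ref{lem:devissage}, $\psi$ is bijective in each bounded degree when $V'$ is a weight. By d\'evissage the same holds for all $V'\in\cR_K$.

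Both sides vanish in degrees above $3f$. On the left, the compact open subgroups of $G/Z$ that occur have cohomological dimension $3f$. On the right, the sheaves $\sExt^i$ vanish for $i>2f$, and each $\cX(\sigma)$ has cohomological dimension at most $f$. The theorem now follows from Section~\ref{ss:ultra}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
It suffices to show that $\mathfrak F$ is bijective on $\Ext^*_G([\sigma'],[\sigma])$, for sequences of weights $\sigma,\sigma'$ whose genericity tends to infinity. If their distance is bounded, this is the preceding argument applied to the descent $\mathfrak F$.

Otherwise the two sheaves have disjoint supports, and we must show that the $\Ext$ groups for $G$ vanish. By the proof of Proposition~\ref{prop:test}, each of the $2^f$ families near $\sigma$ contains one of the $2^f$ characters $\chi_*$. So $A^*(\chi)=0$ for every $\chi$ near $\sigma'$, by Proposition~\ref{prop:tree}. Now apply Lemma~\ref{lem:devissage}, centred at $\sigma'$, with $B^*=0$.
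\end{proof}

\section{Applications}\label{sec:app}

\subsection{Extensions between compact inductions}
In this subsection $N$ is sufficiently large in terms of $f$.

\begin{cor}
Let $\sigma$ and $\sigma'$ be $N$-generic. If $\cX(\sigma)$ and $\cX(\sigma')$ are disjoint, then $\Ext^i_G([\sigma],[\sigma'])=0$ for all $i$. If they meet in codimension $c$, then this group vanishes for $i<c$.
\end{cor}
\begin{proof}
For distant weights this was shown in the proof of Theorem~\ref{thm:B}. Otherwise apply Theorem~\ref{thm:A}. Since $\cX(\sigma')$ is smooth, the sheaves $\sExt^i(\fA\sigma,\fA\sigma')$ vanish for $i<c$.
\end{proof}

\begin{cor}
Let $\chi=\sigma^{I_1}$ with $\sigma$ being $N$-generic. The derived Hecke algebra $\Ext^*_G(\cInd_{IZ}^G\chi,\cInd_{IZ}^G\chi)$ is isomorphic to $\Ext^*_\cX(\cL,\cL)$, for a line bundle $\cL$ on the special fibre $\mathcal Z_\chi$ of the potentially Barsotti--Tate stack of type $\Ind\chi$.
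\end{cor}
\begin{proof}
Combine Theorem~\ref{thm:A} with Lemma~\ref{lem:cyclic}.
\end{proof}

\subsection{Locality of patching}
For the diagram formed by the $K_1$- and $I_1$-invariants of $\pi_x$, locality was proved in \cite{DL}. The following statement concerns the patched modules themselves, together with all Hecke operators between them.

\begin{cor}
On the category of Theorem~\ref{thm:A}, the functor $M_x$ depends only on the local Galois representation $x$, up to adjoining formal variables.
\end{cor}
\begin{proof}
The arguments of Section~\ref{sec:descent} are unchanged if we allow several patched modules at the same point. All of them are then pullbacks of the same functor~$\fA$.
\end{proof}

\begin{thebibliography}{BHHMS25}
\bibitem[BHHMS23]{BHHMS23} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, B.~Schraen, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $\GL_2$}, Invent. Math. 234 (2023).
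\bibitem[BHHMS25]{BHHMS25} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, B.~Schraen, \emph{Finite length for unramified $\GL_2$}, arXiv:2501.03644.
\bibitem[BP]{BP} C.~Breuil, V.~Pa\v{s}k\={u}nas, \emph{Towards a modulo $p$ Langlands correspondence for $\GL_2$}, Mem. Amer. Math. Soc. 216 (2012).
\bibitem[BSS]{BSS} T.~Barthel, T.~Schlank, N.~Stapleton, \emph{Chromatic homotopy theory is asymptotically algebraic}, Invent. Math. 220 (2020).
\bibitem[CEGGPS]{CEGGPS} A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty, V.~Pa\v{s}k\={u}nas, S.~W.~Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).
\bibitem[CEGS]{CEGS} A.~Caraiani, M.~Emerton, T.~Gee, D.~Savitt, \emph{The geometric Breuil--M\'ezard conjecture for two-dimensional potentially Barsotti--Tate Galois representations}, Algebra Number Theory 19 (2025).
\bibitem[Cha]{Chan} H.~Chan, \emph{Breuil's lattice conjecture for $\GL_2(K)$}, arXiv:2512.00178.
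\bibitem[DEG22]{DEG22} A.~Dotto, M.~Emerton, T.~Gee, \emph{Localization of smooth $p$-power torsion representations of $\GL_2(\Q_p)$}, arXiv:2207.04671.
\bibitem[DEG26]{DEG26} A.~Dotto, M.~Emerton, T.~Gee, \emph{A categorical $p$-adic Langlands correspondence for $\GL_2(\Q_p)$}, arXiv:2603.26887.
\bibitem[DL]{DL} A.~Dotto, D.~Le, \emph{Diagrams in the mod $p$ cohomology of Shimura curves}, Compos. Math. 157 (2021).
\bibitem[DLH]{DLH} A.~Dotto, B.~V.~Le Hung, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for inner forms of $\GL_2$}, arXiv:2604.15164.
\bibitem[EG]{EG} M.~Emerton, T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215 (2023).
\bibitem[EGH]{EGH} M.~Emerton, T.~Gee, E.~Hellmann, \emph{An introduction to the categorical $p$-adic Langlands program}, arXiv:2210.01404.
\bibitem[EGS]{EGS} M.~Emerton, T.~Gee, D.~Savitt, \emph{Lattices in the cohomology of Shimura curves}, Invent. Math. 200 (2015).
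\bibitem[FLH]{FLH} T.~Feng, B.~V.~Le Hung, \emph{Mirror symmetry and the Breuil--M\'ezard conjecture}, arXiv:2310.07006.
\bibitem[GK]{GK} T.~Gee, M.~Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi 2 (2014).
\bibitem[GKKSW]{GKKSW} A.~Guzman, K.~Kansal, I.~Kountouridis, B.~Savoie, X.~Wang, \emph{Smoothness of components of the Emerton--Gee stack for $\GL_2$}, arXiv:2209.09439.
\bibitem[HJKLW]{HJKLW} E.~O.~Hjelle, L.~Jaburi, R.~Knak, H.~Lee, S.~Wang, \emph{Functions on irreducible components of the Emerton--Gee stack}, arXiv:2306.00141.
\bibitem[HW]{HW} Y.~Hu, H.~Wang, \emph{On the mod $p$ cohomology for $\GL_2$: the non-semisimple case}, Camb. J. Math. 10 (2022).
\bibitem[JNWE]{JNWE} C.~Johansson, J.~Newton, C.~Wang-Erickson, \emph{Moduli stacks of Galois representations and the $p$-adic local Langlands correspondence for $\GL_2(\Q_p)$}, preprint (2024).
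\bibitem[Kan]{Kan} K.~Kansal, \emph{Codimension one intersections between components of the Emerton--Gee stack for $\GL_2$}, arXiv:2210.05002.
\bibitem[Kir]{Kir} A.~A.~Kirillov, \emph{Family algebras}, Electron. Res. Announc. Amer. Math. Soc. 6 (2000).
\bibitem[Lee]{Lee} H.~Lee, \emph{Spectral mod $p$ Satake isomorphism for $\GL_n$}, arXiv:2402.14011.
\bibitem[LLHLM]{LLHLM} D.~Le, B.~V.~Le Hung, B.~Levin, S.~Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).
\bibitem[OS]{OS} R.~Ollivier, P.~Schneider, \emph{The modular pro-$p$ Iwahori--Hecke Ext-algebra}, Proc. Sympos. Pure Math. 101 (2019).
\bibitem[Ron]{Ron} N.~Ronchetti, \emph{A Satake homomorphism for the mod $p$ derived Hecke algebra}, arXiv:1808.06512.
\bibitem[Wan]{Wang} Y.~Wang, \emph{On the mod $p$ cohomology for $\GL_2$}, arXiv:2209.09639.
\end{thebibliography}

\end{document}
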